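# Fully Dynamic Edge Orientation in Sublogarithmic Worst-Case Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every graph of arboricity $\alpha$ can be oriented with maximum out-degree $\alpha$. We study how to keep the out-degree at $O(\alpha)$ under edge insertions and deletions when every single update must be fast. Our algorithm takes time $\sqrt{\log n}\,(\log\log n)^{O(1)}$ on every update, with high probability, even against an adaptive adversary. The best previous bound was $O(\log^3 n\log\alpha)$. To our knowledge, no $o(\log n)$ bound was known even for forests with insertions only.

More generally, we obtain out-degree $O(\alpha\beta)$ in time $\sqrt{(\log n)/\beta}\,(\log\log n)^{O(1)}$. As applications, we maintain a maximal matching in graphs of constant arboricity in worst-case time $(\log n)^{1/3+o(1)}$, and we turn any static guarantee for Cuckoo hashing with constant-size bins into a dynamic guarantee with sublogarithmic latency.

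**Keywords:** edge orientation, dynamic graph algorithms, random walks, Cuckoo hashing

## 1 Introduction

A low-out-degree orientation makes each vertex responsible for only a few edges. Many data structures for sparse graphs are built on this idea, and their update times depend on how quickly the orientation can be repaired.

We consider a simple $n$-vertex graph that starts empty and undergoes edge insertions and deletions. Its arboricity never exceeds a known bound $\alpha$. The goal is to keep every out-degree at $O(\alpha)$ while spending little time on each update.

Brodal and Fagerberg [3] achieved amortized time $O(\log n)$ in 1999 and asked for a comparable worst-case bound. The amortized problem has since seen dramatic progress [6, 10, 12]. The worst-case problem has remained open even for planar graphs, where the best bound is $O(\log^3 n)$ (see [13, Question 1.1]). We answer the question for randomized algorithms, with a bound that is polynomially smaller than $\log n$.

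**A warmup: two ways to handle an overloaded vertex.** The algorithm of [3] flips all the out-edges of any vertex whose out-degree is too large, and repeats until no such vertex remains. This keeps the out-degree at $O(\alpha)$, but one insertion can start a very long cascade.

The algorithm of Berglin and Brodal [2] makes a fixed number of flips per update, always at a vertex of largest out-degree. This keeps every update fast, but unfinished work accumulates, and the out-degree bound gains a logarithmic term. *Can one avoid both the long cascades and the accumulated backlog?*

**Our results.** We work on a word RAM that can draw uniformly random integers in constant time. A deletion supplies a pointer to its edge. The adversary may inspect the data structure and all past random choices. "With high probability" means with probability $1-n^{-a}$ for any desired constant $a$.

**Theorem 1.** *Let $1\le\beta\le\log n$ be an integer. There is an algorithm that, with high probability on any adaptively chosen sequence of $\mathrm{poly}(n)$ updates, explicitly maintains an orientation of out-degree $O(\alpha\beta)$ and spends time*
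$$\sqrt{(\log n)/\beta}\cdot(\log\log n)^{O(1)}$$
*on every update.*

The main case is $\beta=1$. We make no effort to optimize the constants or the power of $\log\log n$, both of which are large. We also do not know whether the exponent $1/2$ is optimal. The known lower bound for constant out-degree is $\Omega(2^{\log^*n})$ [16].

**Related work on edge orientations.** Worst-case bounds were first obtained by Kopelowitz, Krauthgamer, Porat, and Solomon [11]. The results closest to ours are listed below.

| Setting | Out-degree | Worst-case time | Source |
|---|---|---|---|
| Incremental forests | $3$ | $O(\log n\log\log n)$, randomized | [1] |
| Forests, outerplanar graphs | $O(1)$ | $O(\log n)$, randomized | folklore, [13] |
| Arboricity $\alpha$ | $O(\alpha+\log n)$ | $O(\min\{\alpha,\log n\}+\log^{(k)}n)$, any fixed $k$ | [2, 12] |
| Arboricity $\alpha$ | $O(\alpha)$ | $O(\log^3n\log\alpha)$ | [4] |
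| Arboricity $\alpha$ | $O(\alpha)$ | $\sqrt{\log n}\,(\log\log n)^{O(1)}$, randomized | Theorem 1 |

Our starting point is the Dancing-Walk Algorithm of Bender, Kopelowitz, Kuszmaul, Porat, and Stein [1]. From it we take the idea that spare capacity should be spent only at the end of a long random walk. On incremental forests, their algorithm flips only $O(\log\log n)$ edges per insertion. Our number of flips is bounded only by our running time.

We also use fractional orientations, as in [4, 5, 15], the level-by-level analysis of greedy emptying from [2, 7], and the comparison with a second orientation from [3]. Two results enter as black boxes: Dhulipala's amortized bound [6], which builds on Hiken and Wein [10], and the algorithm of Chekuri et al. [4], which we run on a graph of polylogarithmic size.

### 1.1 Applications to Matching and Cuckoo Hashing

Dynamic maximal matching reduces to edge orientation [14], and the algorithm of [2] gives worst-case time $O(\alpha+\log n)$ in this way. Theorem 1 gives $O(\alpha)+(\alpha\log n)^{1/3}(\log\log n)^{O(1)}$.

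Bender et al. [1] use orientations to convert static guarantees for Cuckoo hashing into dynamic ones. Their transformation starts from bins of size one and has latency $O(\log n\log\log n)$. Ours starts from bins of any constant size and has latency $(\log n)^{1/2+o(1)}$.

### 1.2 Outline

Section 2 explains the ideas informally, and the appendices contain the proofs. Appendix A treats graphs of small maximum degree, allowing short bursts of work. Appendix B reduces general graphs to this case. Appendix C removes the bursts and proves Theorem 1. Appendix D gives the applications, and Appendix E proves a concentration bound.

## 2 Technical Overview

### 2.1 The Leaky-Walk Algorithm

**Where the logarithm comes from.** Suppose that an algorithm always works on a most heavily loaded vertex. Divide the possible loads into levels of width $w$. If the number of vertices that can exceed a level shrinks by a factor $s$ from each level to the next, then the backlog is about $w\log n/\log s$. We would like narrow levels and a large shrinkage factor.

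**Two gains from one walk.** Each edge is shared fractionally between its endpoints. To relieve a vertex, we send a small mass along a random walk. The walk carries its entire mass for $d$ steps, and then *leaks* the mass in $t$ equal portions at the next vertices that it visits.

The small portions permit levels of width $O(\alpha/t)$. The long prefix gives a shrinkage factor of $2^{\Omega(d)}$, because an adversary needs exponentially many heavily loaded vertices in order to catch the leaks. The costs $d$ and $t$ add, while the gains multiply. We can therefore take both to be about $\sqrt{\log n}$.

**The challenge: hubs.** An ordinary random walk does not provide this shrinkage. A vertex with many incoming edges and few outgoing edges can collect walks that had already spread out. Indeed, ordinary walks can need polynomially many steps even in series-parallel graphs [13].

We avoid this through the definition of load. A vertex has separate budgets for its large shares, its somewhat smaller shares, and so on. The budget that an arriving walk violates determines the edges by which it may leave. This has two consequences.

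- **The Balance Property.** A walk that enters a vertex along its $p$-th largest share has $\Omega(p)$ exits to choose from. It also always has many more than $\alpha$ exits.
- **The Contraction Property.** The transition probabilities are dominated by a matrix whose powers decay exponentially in Euclidean norm. Thus, for any small set, only a few starting edges give a significant chance of hitting that set late in a walk.

### 2.2 Analyzing Walks in a Changing Graph

**A problem: the transition matrix changes.** Both the adversary and the walks modify the shares. We analyze a time interval using a single matrix, fixed when the interval begins. This matrix remains valid on every edge that is neither new nor repeatedly traversed.

**The core.** Call an edge *risky* if the matrix is invalid on it, or if a walk from it is likely to meet such an edge or to leak in a bad place. By contraction, there are few risky edges. A walk at a vertex with few risky edges therefore escapes with constant probability.

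The remaining vertices form the *core*. Since the graph is sparse, the core spans only a small fraction as many old edges as there are risky edges. An amortized argument then shows that walks cannot spend long inside it.

### 2.3 From Small Degrees and Short Bursts to the Full Theorem

The analysis above needs maximum degree $\alpha\,\mathrm{polylog}\,n$. We achieve this by letting each vertex take $O(\alpha)$ edges away from its neighbors. A simple greedy rule suffices here, since a polylogarithmic backlog is acceptable.

The analysis also permits polylogarithmic bursts of work. During a burst, new edges wait in a queue. They form a graph of polylogarithmic size, which a known algorithm can orient in $(\log\log n)^{O(1)}$ time per update.

## A An Algorithm for Graphs of Small Degree

Throughout the appendices, logarithms are base two, $n$ is sufficiently large, and
$$\lambda=\lceil4\log\log n\rceil,\qquad D=\alpha\log^3n.$$
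An ***end*** is a pair $(v,e)$ in which $v$ is an endpoint of the edge $e$. An edge that is deleted and reinserted counts as a new edge. Recall that, in a graph of arboricity at most $\alpha$, any $k$ vertices span at most $\alpha k$ edges.

**Two tools.** The first tool is used only in the analysis.

**Theorem 2** (Dhulipala [6, Theorem 1]). *On an initially empty simple graph of arboricity at most $\alpha$, the deterministic online algorithm of [3] maintains out-degree $9\alpha$ with $O(N\log\log n)$ flips during the first $N$ updates.*

From any given moment we can start a ***reference orientation***. The edges present at that moment receive a fixed orientation of out-degree at most $\alpha$, and later edges are oriented by Theorem 2. The reference orientation has out-degree at most $10\alpha$ and makes $O(\lambda N)$ flips in its first $N$ updates. It depends only on the past.

The second tool is a standard adaptive Chernoff bound, proved in Appendix E.

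**Claim 3.** *Let $Z_1,Z_2,\ldots\in[0,1]$ be revealed in order, and let $p_i$ be the expectation of $Z_i$ given the past. With probability at least $1-2e^{-z}$, every $k$ satisfies*
$$\tfrac12\sum_{i\le k}p_i-z\ \le\ \sum_{i\le k}Z_i\ \le\ 2\sum_{i\le k}p_i+z.$$

We apply the claim to polynomially many sequences, with $z=O(\log n)$.

**Shares and loads.** For the rest of this appendix, assume that the maximum degree never exceeds $D$. Let $c$ be a sufficiently large absolute integer constant, and set
$$\Delta=c\alpha\beta,\qquad t=\Big\lceil\sqrt{(\log n)/\beta}\,\Big\rceil,\qquad d=4\lambda^7t,\qquad \mu=\lambda^{-4},\qquad r=\lambda^6.$$
Let $h=t\beta$ and $w=\Delta/h$. The ***levels*** are $\ell_i=\Delta+iw$ for $0\le i\le h$, so that $\ell_h=2\Delta$. We will use the inequalities
$$d\le\log n,\qquad h\ge\sqrt{\log n},\qquad dh\ge\lambda^7\log n,\qquad \alpha\mu/t\le w/2,\qquad D/w\le\log^4n.\tag{1}$$

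Each end has a ***share*** $x(v,e)\ge0$, and the two shares of an edge sum to $1$. An edge is directed out of an endpoint whose share is at least $1/2$. For $j\ge0$, define
$$\theta_j=\frac1{j+3},\qquad C_j(v)=\sum_{e\ni v}\big(x(v,e)-\theta_j\big)^+,\qquad E_j(v)=\{e\ni v:\ x(v,e)\ge\theta_j+\mu\}.$$
The ***load*** of $v$ is $\max_{j\ge0}4^{-j}C_j(v)$. Since $C_j(v)\le D\le\Delta4^\lambda$, only indices $j<\lambda$ can satisfy $C_j(v)>\Delta4^j$.

**The Leaky-Walk Algorithm.** To start a ***walk***, find the highest level $\ell$ that some load exceeds, and choose $v$ and $j$ with $C_j(v)>\ell4^j$. Give the walk mass $m=\mu$, and repeat the following.

1. ***Step.*** Choose $e=vu$ uniformly from $E_j(v)$. Move mass $m$ from $x(v,e)$ to $x(u,e)$.
2. Let $j$ be the least index with $C_j(u)>\Delta4^j$ and $x(u,e)>\theta_j$. If there is no such index, end the walk.
3. ***Leak*** at $u$, by decreasing $m$ by $\mu/t$, provided that all of the following hold:
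   - the walk has taken more than $d$ steps;
   - the load of $u$ was at most $2\Delta$ just before this step;
   - the walk has leaked at $u$ fewer than $\alpha$ times.
4. If $m=0$, end the walk. Otherwise set $v=u$.

To process an update, first apply it to the graph. A new edge gives share $1$ to an arbitrary endpoint. Then run $r$ ***regular walks***, stopping early if all loads are at most $\Delta$. Finally, run ***extra walks*** for as long as some load exceeds $2\Delta$.

**Analyzing the Leaky-Walk Algorithm.** The goal of this appendix is the following theorem.

**Theorem 4.** *The Leaky-Walk Algorithm keeps every out-degree at most $18\Delta$ after every step. With high probability, for all $N$, any $N$ consecutive updates take total time at most $\lambda^2dr\,(N+\log^2n)$.*

An ***operation*** is either a walk or the application of an update to the graph. A ***starting moment*** is a moment just before an update or a regular walk. There are polynomially many starting moments.

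Fix a starting moment and a level $\ell=\ell_i$ with $i\ge1$. Let $S_0$ be the set of vertices whose load exceeds $\ell-w$ at that moment. A ***visit*** to a vertex consists of a walk's arrival there and its next departure, if there is one. A leak is ***harmful*** if the vertex has load greater than $\ell$ at the end of the visit. For an interval that begins at the starting moment and contains $N$ updates and $M$ walks, put
$$X=N+M+2^{-d/2}D|S_0|+\log n.$$

The main step is to show that $S_0$ affects the walks only through this exponentially discounted term.

**Proposition 5.** *With high probability, for every starting moment and every such level, every such interval contains $O(dX)$ steps and $O(X/\lambda^2+t\log n)$ harmful leaks.*

We begin with two deterministic properties of the algorithm.

**Lemma 6.** *If $C_i(u)=y$ before a visit to $u$, then $C_i(u)\le\max\{y+\varepsilon,\Delta4^i\}$ after it, where $\varepsilon\in\{0,\mu/t\}$ is the mass leaked. No load ever exceeds $3\Delta$.*

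*Proof.* If line 2 finds no index, then each $C_i(u)$ is either unchanged by the arrival or at most $\Delta4^i$. If it finds $j$, the same holds for all $i<j$. For $i\ge j$, the arrival adds at most $m$. The departure removes exactly $m-\varepsilon$, because it uses a share of at least $\theta_j+\mu$.

Insertions and leaks occur only at vertices of load at most $2\Delta$. Hence loads are at most $2\Delta+1$ between visits, and at most $2\Delta+1+\mu$ during them. ∎

Put $\theta_{-1}=1$ and $C_{-1}=0$, and define
$$g_j=\theta_{j-1}-\theta_j,\qquad W_j=\Delta4^j/g_j.$$
The gaps $g_j$ are decreasing, and $\Delta\le W_j\le W_{j+1}\le32W_j$. Since $g_\lambda=\Theta(\lambda^{-2})$, we also have $g_\lambda\ge2\lambda\mu\ge96\mu$.

**Lemma 7** (The Balance Property). *At all times, at most $3W_{j+1}$ shares of a vertex $v$ exceed $\theta_j$. If $C_j(v)>\Delta4^j$, then $|E_j(v)|\ge W_j/8\ge\Delta/8$.*

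*Proof.* A share above $\theta_j$ contributes at least $g_{j+1}$ to $C_{j+1}(v)$, which is at most $3\Delta4^{j+1}$. This proves the first statement.

If $C_j(v)>\Delta4^j$, then $j<\lambda$, and Lemma 6 gives $C_j(v)-C_{j-1}(v)>\Delta4^j/4$. The edges outside $E_j(v)$ contribute a total of at most
$$3\mu W_{j+1}=12\mu\Delta4^j/g_{j+1}\le\Delta4^j/8$$
to this difference. Each edge in $E_j(v)$ contributes at most $g_j$. ∎

In particular, by induction on the steps, line 1 always has an edge to choose.

**A fixed matrix for the interval.** Call an edge ***old*** if it is present at the starting moment, and ***new*** otherwise. Sort the old edges at each vertex $v$ by decreasing share at that moment, and let $\rho(v,e)\ge1$ be the position of $e$ in this order. A step along $e$ into $v$ is said to *arrive at* the end $(v,e)$.

Let $\kappa=2^{15}$. Define a matrix $A$, indexed by the ends of old edges, by
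$$A[(v,e),(u,e')]=\frac{\kappa}{\max\{\rho(v,e),\,\rho(v,e'),\,\Delta\}}\qquad\text{when }e'=vu.$$
All other entries are zero. From now on, steps and traversals are counted from the starting moment.

**Lemma 8.** *Suppose that a walk has just arrived at $(v,e)$, where $e$ is old and has been traversed at most $2\lambda$ times. Then any given edge is chosen next with probability at most $\kappa/\rho(v,e)$. An old edge $e'=vu$ that has been traversed at most $2\lambda$ times is chosen with probability at most $A[(v,e),(u,e')]$.*

*Proof.* We may assume that the walk continues, say with index $j<\lambda$. Each edge is chosen with probability at most $8/W_j$.

The share $x(v,e)$ exceeds $\theta_j$, and it has moved by at most $2\lambda\mu\le g_{j+1}$. It therefore exceeded $\theta_{j+1}$ at the starting moment. By Lemma 7,
$$\rho(v,e)\le3W_{j+2}\le3072W_j.$$
The same reasoning applies to $e'$ if $e'\in E_j(v)$. Since $\Delta\le W_j$ and $8\cdot3072\le\kappa$, both bounds follow. ∎

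The next proof combines a classical inequality for the kernel $1/\max\{p,q\}$ [8] with the use of an orientation to bound a spectral norm, as in Hayes [9]. All vector norms are Euclidean, and matrix norms are the corresponding operator norms.

**Lemma 9** (The Contraction Property). *For all $i\ge0$, we have $\|A^i\|\le16\kappa\,4^{-i}$.*

*Proof.* Write $A=RJ$, where $J$ swaps the two ends of each edge. The matrix $R$ is symmetric and has one block for each vertex, with entries $\kappa/\max\{p,q,\Delta\}$ indexed by positions $p,q$. Since
$$\sum_{q\ge1}\frac{q^{-1/2}}{\max\{p,q\}}\le4p^{-1/2},$$
Schur's test gives $\|R\|\le4\kappa$.

Fix an orientation of the old edges with out-degree at most $\alpha$, and let $\Pi$ project onto the tail ends. Each block of $R\Pi$ has at most $\alpha$ nonzero columns. Each such column has squared norm at most
$$\kappa^2\sum_{p\ge1}\max\{p,\Delta\}^{-2}\le2\kappa^2/\Delta.$$
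Thus $\|R\Pi\|\le\kappa\sqrt{2/c}$.

Because $J$ exchanges heads and tails, we have $J=\Pi J+J\Pi$. For large $c$, it follows that
$$\|A^2\|\le\|RJR\|\le2\|R\|\,\|R\Pi\|\le8\kappa^2\sqrt{2/c}\le1/16.$$
Together with $\|A\|\le4\kappa$, this proves the lemma. ∎

**Risky edges and the core.** Call a step a ***repeat*** if its edge was also traversed at least $\lambda$ steps earlier. Each edge has at most $\lambda$ traversals that are not repeats.

The ***credit*** of a vertex is the total mass that it has received from insertions and leaks since the starting moment. By Lemma 6, between visits,
$$\text{load}\ \le\ \max\{\text{load at the starting moment},\ \Delta\}+\text{credit}.\tag{2}$$
We track three sets, from which nothing is ever removed.

- $T$ contains the new edges, and the edges on which a repeat has occurred.
- $U$ contains the edges that have been traversed.
- $S$ contains $S_0$ and the vertices with credit at least $w/2$.

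On the ends of old edges, define
$$f_T(v,e)=\min\Big\{1,\frac{\kappa\deg_T(v)}{\rho(v,e)}\Big\},\qquad f_U(v,e)=\mathbf 1[e\in U],\qquad f_S(v,e)=\mathbf 1[v\in S],$$
$$\phi=\sum_{i\ge0}2^iA^i\big(f_T+2^{-\lambda/2}f_U+2^{-d/4}f_S\big).$$
An edge is ***risky*** if it lies in $T$ or has an end with $\phi>1/4$. The ***core*** $K$ is the set of vertices incident to at least $\Delta/16$ risky edges. The core only grows. Let $F$ be the set of edges seen so far, including deleted ones, that have both endpoints in $K$.

For an integer $y\ge0$, we have $\sum_{p\ge1}\min\{1,y/p\}^2\le2y$. Hence $\|f_T\|^2\le4\kappa|T|$. Also $\|f_U\|^2\le2|U|$ and $\|f_S\|^2\le D|S|$. By Lemma 9, the number of risky edges is at most
$$|T|+16\|\phi\|^2\le\kappa'\big(|T|+2^{-\lambda}|U|+2^{-d/2}D|S|\big),$$
where the constant $\kappa'$ does not depend on $c$. The size of $K$ is at most $32/\Delta$ times this quantity. Taking $c\ge128\kappa'$, we obtain
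$$|F|\le\alpha|K|+N\le\tfrac14\big(|T|+2^{-\lambda}|U|+2^{-d/2}D|S|\big)+N.\tag{3}$$

**Dividing walks into trials.** For the analysis, we cut each walk into consecutive ***trials***. A trial that starts in the current core consists of one step, called a ***core step***.

Any other trial is a ***flight***. Its steps are numbered $0,1,2,\ldots$, and it is judged using the values of $T,U,S,\phi$ at its start. The flight stops and ***fails*** at the first step $i$ for which one of the following holds:

- (a) $i=0$ and the edge is risky;
- (b) the edge lies in $T$;
- (c) $i\ge\lambda$ and the step is a repeat;
- (d) $i\ge d/2$ and the step enters a vertex of $S$.

The failure is ***late*** if $i\ge\lambda$. If the walk ends without the flight failing, the flight ***succeeds***. A flight contains at most $\lambda+1$ repeats.

**Lemma 10.** *A flight has at most $2d$ steps, and a non-failing step $i\ge d/2$ makes no harmful leak. Given the past, a flight succeeds with probability at least $1/4$ and fails late with probability at most $1/d$.*

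*Proof.* By (1) and (2), throughout the flight a vertex outside $S$ has load at most
$$(\ell-w)+w/2+\alpha\mu/t\le\ell\le2\Delta$$
between visits. This proves the statement about harmful leaks.

Suppose that none of the steps $d,\ldots,2d-1$ fails or ends the walk. Let $Q$ be the set of vertices at which the walk has by then leaked $\alpha$ times, so that $|Q|\le t/\alpha$. Each of these $d$ steps either leaks or enters $Q$. Thus all but $2t+1$ of them have both endpoints in $Q$. They use old edges, of which $Q$ spans at most $t$, and they are not repeats. So $d\le2t+1+\lambda t$, a contradiction.

We turn to the probabilities. The flight starts outside the core, so by Lemma 7 it avoids (a) with probability at least $1/2$. Condition on this, and let $a$ be the end at which step $0$ arrives. Then $\phi(a)\le1/4$.

Until the flight fails, an edge outside $T$ has at most $\lambda$ traversals that are not repeats and at most $\lambda$ that are. Lemma 8 therefore applies. For any end $b$ whose edge is outside $T$, the probability that step $i$ occurs and arrives at $b$ is at most $A^i[a,b]$. We bound each kind of failure in turn.

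- Failure (b) occurs at step $i+1$ with probability at most $(A^if_T)(a)$. These probabilities sum to at most $1/4$. Those with $i+1\ge\lambda$ sum to at most $2^{-\lambda}$. In the remaining cases we may assume that the edge is outside $T$.
- Failure (c) on an edge of $U$ has probability at most $\sum_{i\ge\lambda}(A^if_U)(a)\le2^{-\lambda/2}$.
- Any other failure (c) returns to an edge used at least $\lambda$ steps earlier in the same flight. Condition on the flight up to the earlier step, and take a union bound over that step. The probability is at most $2d\sum_{s\ge\lambda}2\|A^s\|=O(d4^{-\lambda})$.
- Failure (d) has probability at most $\sum_{i\ge d/2}(A^if_S)(a)\le2^{-d/4}$.

Late failures thus have total probability $O(\log^{-2}n)\le1/d$. Success has probability at least $\frac12(\frac34-\frac1d)\ge\frac14$. ∎

It remains to control the core steps. We now also allow the interval to end between two trials of a walk, with $M$ counting all the walks begun.

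**Lemma 11.** *With high probability, every such interval has $O(X)$ flights and $O(X/d+\log n)$ late failures, and its core steps move total mass $O(\lambda X)$.*

*Proof.* Let $Y$ be the number of flights. At most $M$ of them succeed. By Lemma 10 and Claim 3, we have $Y\le8M+O(\log n)$, and there are at most $2Y/d+O(\log n)$ late failures.

Take $T,U,S,K,F$ at the end of the interval. A core step along an edge outside $F$ leaves the core. It is therefore followed by a flight, unless it is the last step of its walk in the interval. So there are at most $Y+M$ such steps. Consequently,
$$\begin{aligned}
|T|&\le N+|F|+(Y+M)+(\lambda+1)Y,\\
|U|&\le|F|+(Y+M)+2dY,\\
|S|&\le|S_0|+2(N+M)/w.
\end{aligned}$$
Substituting into (3) and using (1) gives $|F|\le|F|/2+O(\lambda X)$. Hence $|F|=O(\lambda X)$.

Start a reference orientation at the starting moment. Let $\Gamma$ be the mass moved by core steps, and let $\Gamma'$ be the part of it that moves from tail to head in the reference orientation. A step goes in that direction with conditional probability at most $10\alpha/(\Delta/8)\le1/8$, and its mass is fixed before its edge is chosen. By Claim 3,
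$$\Gamma'\le\Gamma/4+O(\log n).$$

The rest of the argument is deterministic. Let $\Psi\ge0$ be the sum of the heads' shares over the edges of $F$ that are currently present.

- The initial value of $\Psi$ and all increases due to insertions total at most $|F|$.
- Reference flips add $O(\lambda N)$, and deletions add nothing.
- Core steps from tail to head add at most $\Gamma'$.
- Flights traverse edges of $F$ at most $\lambda|F|+(\lambda+1)Y$ times, adding at most $\mu$ each time.
- Core steps from head to tail subtract at least $\Gamma-\Gamma'-(Y+M)$.

It follows that $\Gamma-2\Gamma'\le O(\lambda X)$, and so $\Gamma=O(\lambda X)$. ∎

We can now prove the proposition.

*Proof of Proposition 5.* By a union bound, Lemma 11 holds for all starting moments and levels. Flights account for $O(dX)$ steps. Each core step moves mass at least $\mu/t$, so there are $O(\lambda^5tX)=O(dX)$ core steps. This bound also holds partway through a walk, so every walk terminates.

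Consider a walk that makes a harmful leak. It has more than $d$ steps. By Lemma 10, none of its first $d/2$ steps belongs to a successful flight. So either the walk contains a late failure, or each of its first $d/2$ steps is a core step of mass $\mu$ or lies in a flight with at most $\lambda$ steps. The number of such walks is at most
$$O(X/d+\log n)+\frac{O(\lambda X/\mu)+O(\lambda X)}{d/2}=O(\lambda^5X/d+\log n).$$
Each of them leaks at most $t$ times, and $d=4\lambda^7t$. ∎

Finally, we apply the proposition one level at a time.

*Proof of Theorem 4.* Each out-edge of $v$ contributes at least $1/6$ to $C_0(v)$, which is at most $3\Delta$. This gives the out-degree bound.

Assume the conclusion of Proposition 5. Consider an interval that begins at a starting moment with all loads at most $\ell$. Let $M_\ell$ count its walks that begin while some load exceeds $\ell$. The potential
$$\sum_v\sum_{j<\lambda}\Big\lceil\big(C_j(v)-\ell4^j\big)^+/\mu\Big\rceil$$
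starts at zero. It drops by at least one when any of these $M_\ell$ walks leaves its first vertex. An insertion raises it by at most $\lambda^5$. By Lemma 6, a visit with a harmful leak raises it by at most $\lambda$, and other visits do not raise it. Writing $\sigma=2^{-d/2}D|S_0|$, we get
$$M_\ell\le\lambda^5N+O\big((N+M+\sigma)/\lambda+\log^2n\big).\tag{4}$$

Let $n_i$ be the largest number of vertices that simultaneously have load above $\ell_i$, over all moments between operations. Fix $1\le i<h$ with $n_{i+1}>0$, and take a moment attaining $n_{i+1}$. Go back to the last moment between operations at which all loads were at most $\ell=\ell_i$. This is a starting moment, since an extra walk requires a load above $2\Delta$.

In the resulting interval, every walk except possibly the first counts toward $M_\ell$. Every update except possibly the last is followed by $r$ walks, so $N\le1+M/\lambda^6$. Thus (4) gives $N+M=O(\sigma+\log^2n)$.

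By (2), each vertex that ends above $\ell_{i+1}$ has credit at least $w$. The total credit is at most $N+M$. Since $|S_0|\le n_{i-1}$, we conclude from (1) that
$$wn_{i+1}\le O\big(2^{-d/2}Dn_{i-1}+\log^2n\big)\le2^{-d/4}\,wn_{i-1}+O(\log^2n).$$
Now $wn_0,wn_1\le\mathrm{poly}(n)$ and $dh\ge\lambda^7\log n$. Iterating gives $wn_{h-1}=O(\log^2n)$. In particular, for the level $\ell=2\Delta$ we always have $\sigma=O(\log^2n)$.

Any run of $N$ consecutive updates begins with all loads at most $2\Delta$, and it satisfies $M\le rN+M_{2\Delta}$. By (4), $M=O(rN+\log^2n)$. This holds for every prefix of the run, so the extra walks terminate. By Proposition 5, the run takes $O(d(rN+\log^2n))$ steps.

Each step can be implemented in $O(\lambda)$ time. All shares are multiples of $\mu/t$, so the arithmetic is exact. For every $j<\lambda$, each vertex stores $C_j(v)$ and a resizable array for $E_j(v)$. It also stores a leak counter stamped with the number of the last walk to use it. Vertices are kept in lists according to the highest level that they exceed, and the at most $h+1=O(\log n)$ nonempty lists are kept in a balanced tree. The stated time bound follows, with a spare factor of $\lambda$ absorbing the constants. ∎

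## B Reducing the Maximum Degree

This appendix splits the input graph into a part that is already oriented and a part $H$ to which Theorem 4 applies.

**Lodging ends with neighbors.** Each end $(v,e)$ of an edge $e=vu$ is either ***at home*** at $v$ or ***lodged*** with $u$. An edge with a lodged end is directed out of a vertex that lodges one of its ends. The graph $H$ consists of the edges with both ends at home. Let $k(v)$ be the number of ends at home at $v$.

A new edge has both ends at home. After each update we make $\lambda^2$ ***moves***, stopping early if $k(v)\le80\alpha$ for all $v$. A move works as follows.

1. Select a vertex $v$ maximizing $k(v)$.
2. Lodge a uniformly random home end of $v$ with the other endpoint $u$ of its edge.
3. If $u$ now lodges more than $80\alpha$ ends, send a uniformly random one of them home.

Keeping the vertices in buckets according to $k(v)$, each move takes constant time. Each update causes $O(\lambda^2)$ updates to $H$. The edges outside $H$ contribute at most $80\alpha$ to any out-degree.

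**Lemma 12.** *With high probability, the maximum degree of $H$ never exceeds $D$.*

*Proof.* Fix an integer $\ell\ge80\alpha$. Consider an interval that begins with $\max_vk(v)\le\ell$ and has $\max_vk(v)>\ell$ after each of its $N$ updates and $M$ moves. Then $N\le1+M/\lambda^2$. Every selected vertex has $k(v)\ge\ell$ when it is selected. Let $P$ be the set of selected vertices.

Start a reference orientation at the beginning of the interval, and use it to classify ends as heads or tails. A vertex has at most $10\alpha$ tail ends, and it lodges at most $10\alpha$ head ends. So a move lodges a head with probability at least $7/8$, and sends a head home with probability at most $1/8$. By Claim 3 and a union bound over the beginning of the interval, the first event occurs at least $M/8-O(\log n)$ more times than the second.

We bound this excess from above, one vertex at a time. The ends of a vertex outside $P$ make no positive contribution. Consider $v\in P$.

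- The value $k(v)$ starts at most $\ell$ and is at least $\ell-1$ after the last move that selects $v$. So moves lodge ends of $v$ at most $1+\mathrm{ins}(v)$ more times than they send them home, where $\mathrm{ins}(v)$ counts insertions at $v$.
- Initially at most $10\alpha$ tails of $v$ are lodged. So moves send tails of $v$ home at most $10\alpha+\mathrm{flips}(v)$ more times than they lodge them, where $\mathrm{flips}(v)$ counts reference flips at $v$.

The heads of $v$ therefore contribute at most $11\alpha+\mathrm{ins}(v)+\mathrm{flips}(v)$. Summing gives $M/8\le11\alpha|P|+O(\lambda N+\log n)$, and hence
$$N+M=O(\alpha|P|+\log n).\tag{5}$$

Put $b=\alpha\lceil\log^{3/2}n\rceil$. Let $m_i$ be the largest number of vertices that simultaneously have $k(v)>ib$. For $i\ge1$ with $m_{i+1}>0$, apply (5) with $\ell=ib$ to the interval ending at a moment that attains $m_{i+1}$. The values $k(v)$ increase by at most $2N+M$ in total, so
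$$|P|\le m_{i-1}+(2N+M)/b,\qquad m_{i+1}\le(2N+M)/b.$$
The first inequality and (5) give $N+M=O(\alpha m_{i-1}+\log n)$. The second then gives $m_{i+1}\le(m_{i-1}+1)/3$.

The $m_i$ are integers of size at most $n$, so they reach zero after $O(\log n)$ iterations. Thus $k(v)=O(\alpha\log^{5/2}n)\le D$ at all times. ∎

## C Achieving Worst-Case Running Time

Theorem 4 still allows short bursts of work. We absorb them with the following result.

**Theorem 13** (Chekuri et al. [4]). *On a dynamic graph with $n'$ vertices, one can deterministically maintain an orientation whose out-degree is within a constant factor of the current arboricity, in worst-case time $O(\log^4n')$ per update.*

*Proof of Theorem 1.* Run the algorithm of Appendix B, and place the resulting updates to $H$ in a first-in-first-out queue. The Leaky-Walk Algorithm processes this queue on its own copy of $H$. An update leaves the queue once it has been fully processed.

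The copy is always an earlier version of $H$, so it has arboricity at most $\alpha$. We declare failure if a degree in $H$ ever exceeds $D$, which by Lemma 12 happens with polynomially small probability. Theorem 4 therefore applies.

Each edge of the input graph is oriented in one of three ways.

- An edge outside $H$ is oriented as in Appendix B.
- An edge of $H$ whose insertion is still in the queue is oriented by an instance of Theorem 13.
- Every other edge of $H$ is oriented by the Leaky-Walk Algorithm.

An edge that remains in the copy after leaving $H$ is ignored in the output of the third part. The total out-degree is at most $80\alpha+O(\alpha)+18\Delta=O(\alpha\beta)$.

Let $\tau$ be $\lambda^2dr$ plus the time needed to hand one edge from the second part to the third. Whenever an update joins the queue, we work on the queue for time $2\tau$, or until it is empty. Suppose that $N$ updates have arrived since the queue was last empty, and that it is still nonempty after this work. Theorem 4 gives
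$$2\tau N\le\tau(N+\log^2n),$$
so $N\le\log^2n$.

Hence, with high probability, the queue never holds more than $\log^2n+1$ updates. The instance of Theorem 13 then needs only $O(\log^2n)$ vertices, which we assign from a free list to the endpoints of its edges. Each of its updates takes time $\lambda^{O(1)}$.

An input update causes $O(\lambda^2)$ updates to $H$. Its total cost is therefore
$$O(\lambda^2)\cdot\big(2\tau+\lambda^{O(1)}\big)=t\,\lambda^{O(1)},$$
which is the claimed bound. ∎

## D Maximal Matching and Cuckoo Hashing

Both corollaries hold with high probability for polynomially many adaptively chosen operations.

**Corollary 14.** *A maximal matching in a dynamic graph of arboricity at most $\alpha$ can be maintained in worst-case time $O(\alpha)+(\alpha\log n)^{1/3}(\log\log n)^{O(1)}$.*

*Proof.* We use the reduction of Neiman and Solomon [14]. Every vertex stores a list of its unmatched in-neighbors. When an edge is inserted between two unmatched vertices, we match them. When a vertex loses its partner, it finds an unmatched neighbor, if one exists, by checking its list and scanning its out-neighbors.

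An update changes the status of $O(1)$ vertices, and each of them informs its out-neighbors. Each flip changes $O(1)$ list entries. The update time is thus $O(\alpha\beta)$ plus a constant times that of Theorem 1. Take $\beta=\max\{1,\lfloor((\log n)/\alpha^2)^{1/3}\rfloor\}$. ∎

**Corollary 15.** *Let $s$ be a constant, and let $h_1,h_2$ be any constant-time hash functions into $n$ bins. Suppose that the current set of records can always be placed with at most $s$ records per bin, each record $y$ in bin $h_1(y)$ or $h_2(y)$. Then such a placement with $O(1)$ records per bin can be maintained in worst-case time $\sqrt{\log n}\,(\log\log n)^{O(1)}$ per insertion or deletion.*

*Proof.* Join two distinct bins whenever some current record hashes to both. This simple graph has an orientation of out-degree at most $s$, so its arboricity is at most $2s$. Each edge represents at most $2s$ records.

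Maintain the graph using Theorem 1 with $\beta=1$, and store the records of each edge in its tail bin. Each bin also holds the at most $s$ records that hash only to it. A record's edge can be located by scanning its two bins, and each flip moves $O(1)$ records. ∎

## E Proof of Claim 3

By convexity, conditioned on the past,
$$\mathbb E[e^{Z_i}]\le1+(e-1)p_i\le e^{2p_i},\qquad \mathbb E[e^{-Z_i}]\le1-(1-1/e)p_i\le e^{-p_i/2}.$$
Therefore
$$\exp\Big(\sum_{i\le k}(Z_i-2p_i)\Big)\qquad\text{and}\qquad\exp\Big(\sum_{i\le k}(p_i/2-Z_i)\Big)$$
are nonnegative supermartingales with initial value $1$. By Ville's maximal inequality, each of them ever exceeds $e^z$ with probability at most $e^{-z}$. ∎
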